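\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pro}{\mathbb{P}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Expanding rational maps of K3 surfaces need not come from tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14J28; Secondary: 14E05, 37F80}
\keywords{K3 surfaces, rational self-maps, dynamical degrees, Kummer rigidity}

\begin{abstract}
If the topological degree of a rational self-map of a K3 surface exceeds its first dynamical degree, then its unique measure of maximal entropy is the canonical volume. Endomorphisms of abelian surfaces give such maps on Kummer surfaces, and several rigidity theorems suggest that a torus is always involved. We show that this is not so. We construct self-maps with dynamical degrees $121$ and $256$ on a four-dimensional family of K3 surfaces of Picard number $16$, none of which is isogenous to a Kummer surface. The same mechanism disproves Galkin's conjecture that rational maps of the plane preserving $dx\wedge dy/xy$ are birational.
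\end{abstract}

\maketitle

\section{Introduction}

\subsection{Smooth measures of maximal entropy}
In complex dynamics, an absolutely continuous measure of maximal entropy usually reveals a torus. Zdunik \cite{Zdunik} proved that an endomorphism of $\Pro^1$ of degree at least $2$ with this property is a Latt\`es map, and Berteloot and Dupont \cite{BD} extended this to $\Pro^k$. For surface automorphisms of positive entropy, the corresponding conclusion is that the automorphism is a Kummer example. This is due to Cantat and Dupont \cite{CD} for projective surfaces, and to Filip and Tosatti \cite{FT} for all K3 surfaces. Cantat \cite{Cantat} studied the same phenomenon for non-invertible rational maps of K3 surfaces, and characterized Kummer examples among them under an additional hypothesis.

Few constructions of non-invertible rational self-maps of K3 surfaces are available. The two standard ones are multiplication on the fibres of an elliptic fibration, and multiplication on an abelian surface, which descends to the Kummer surface. See Dedieu \cite{Dedieu} and Chen \cite{Chen}, where the non-existence of such maps on very general K3 surfaces is studied.

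\subsection{Dynamical degrees}
We work over $\C$. Let $f$ be a dominant rational self-map of a smooth projective surface $X$, and let $L$ be an ample class. Write $\lambda_2(f)$ for the topological degree of $f$, and put
$$
\lambda_1(f)=\lim_{n\to\infty}\big((f^n)^*L\cdot L\big)^{1/n}.
$$
One says that $f$ has \emph{large topological degree}, or is \emph{cohomologically expanding}, if $\lambda_2(f)>\lambda_1(f)$. By a theorem of Guedj \cite{Guedj}, such a map has a unique measure of maximal entropy. If $X$ is a K3 surface with holomorphic $2$-form $\omega$, this measure is the probability measure $\vol_X$ proportional to $\omega\wedge\overline{\omega}$.

Fibrewise multiplication by $n$ has $\lambda_1=\lambda_2=n^2$, so it is not expanding. On a Kummer surface, multiplication by $n$ has $\lambda_1=n^2$ and $\lambda_2=n^4$. Composing it, for large $n$, with fixed rational maps gives expanding maps on every K3 surface that both dominates and is dominated by a given Kummer surface.

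Call two K3 or abelian surfaces \emph{isogenous} if their transcendental lattices are isomorphic as rational Hodge structures. This holds whenever one of them dominates the other. The weakest form of the rigidity principle for expanding maps then asks:
\begin{quote}
Is every projective K3 surface with a rational self-map of large topological degree isogenous to a Kummer surface?
\end{quote}
We have not seen this recorded as a formal conjecture, but it holds in all the earlier examples known to us. We show that the answer is negative.

\subsection{Main results}
Let $U$ be the hyperbolic plane, and let $N(m)$ denote the lattice $N$ with its form multiplied by $m$. Define
$$
T=U(2)\oplus U(2)\oplus\begin{pmatrix}-4&2\\2&-8\end{pmatrix}.
$$
The K3 surfaces with transcendental lattice $T$ have Picard number $16$. They are the very general members of a four-dimensional family.

\begin{theorem}[Expanding maps]\label{ThmMain}
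Let $X$ be a projective K3 surface with transcendental lattice isometric to $T$. Then $X$ has a dominant rational self-map $f$ with
$$
\lambda_1(f)=121\quad\mbox{and}\quad\lambda_2(f)=256.
$$
The surface $X$ is not isogenous to any abelian or Kummer surface.
\end{theorem}

\begin{theorem}[Failure of rigidity]\label{ThmMeasure}
For $X$ and $f$ as above, $\vol_X$ is the unique measure of maximal entropy of $f$. It is mixing, and both of its Lyapunov exponents are at least $\log(16/11)$. Nevertheless, no abelian surface dominates $X$.
\end{theorem}

We do not determine whether expanding maps exist in Picard number less than $16$.

On a Kummer surface, multiplication by $2$ is the quotient by a symplectic action of $G=(\Z/2\Z)^4$. We show that the surfaces in Theorem \ref{ThmMain} also carry an action of $G$, with an invariant polarization $L$ of square $56$. The minimal resolution of $X/G$ is a surface of the same kind. It has a polarization $L'$ of square $56$, invariant under a new action of $G$, and the quotient map $\pi$ satisfies
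$$
\deg\pi=16,\qquad \pi^*L'=11L.
$$
We repeat this step, and a count of lattice gluings shows that the resulting chain contains a loop of length at most two.

Symplectic actions and their quotients go back to Nikulin \cite{NikAut}. The closest earlier work is that of Garbagnati and Sarti \cite{GS}, who study the actions of $(\Z/2\Z)^4$, their quotients and their Picard lattices by specializing to Kummer surfaces. Section \ref{SecQuotient} follows that method and contains nothing new. Towers of cyclic symplectic quotients were constructed by Camere and Garbagnati \cite{CG}. What we need in addition is the exact position of each group action relative to the preceding quotient, since this is what gives the inequality $11<16$.

A quotient that is isomorphic to the original surface also settles a problem about the form $\eta=dx\wedge dy/xy$. Galkin conjectured that a rational self-map $\varphi$ of the plane with $\varphi^*\eta=\eta$ is birational; see Belousov \cite{Belousov}. Diller and Lin \cite{DL} proved that if $\varphi$ is dominant and $\varphi^*\eta=\delta\eta$ for a constant $\delta$, then $\delta$ is an integer dividing $\lambda_2(\varphi)$. They left open whether $|\delta|=\lambda_2(\varphi)$. Both the conjecture and this equality fail.

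\begin{theorem}[The logarithmic form]\label{ThmLog}
The rational map
$$
\varphi(x,y)=\left(\frac{y(1+x)^2}{x(1+y)^2},\ \frac{1-xy}{y-x}\right)
$$
has topological degree $2$ and satisfies $\varphi^*\eta=\eta$.
\end{theorem}

\section{Background}

\subsection{Lattices}\label{SecLattices}
All lattices are even and non-degenerate. For a lattice $N$, let $A_N=N^*/N$ be its discriminant group, with its $\Q/2\Z$-valued quadratic form, and put $\disc N=\#A_N$.

Suppose that $N$ and $N'$ are orthogonal complements of each other in a unimodular lattice $\Gamma$. By \cite[\S1.6]{NikForms}, there is an isomorphism $\gamma:A_N\to A_{N'}$ that reverses the sign of the quadratic form and satisfies
\begin{equation}\label{EqGlue}
\Gamma=\{y+y'\in N^*\oplus N'^*:\gamma(\overline{y})=\overline{y'}\}.
\end{equation}
We call $\gamma$ the \emph{gluing map}. In particular, $\disc N=\disc N'$.

Let $v\in N$ satisfy $v^2>0$ and $v\cdot N=d\Z$ with $d>0$. Then $\Z v\oplus v^\perp$ has index $v^2/d$ in $N$, so
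\begin{equation}\label{EqDisc}
\disc(v^\perp)=\frac{v^2}{d^2}\disc N.
\end{equation}

\subsection{K3 surfaces}
We write $T(X)$ for the transcendental lattice of $X$. The following facts can be found in \cite{Huybrechts}; for the last one, see also \cite[Corollary 2.10]{Morrison}.

\begin{proposition}[Standard facts]\label{PropK3}
Let $X$ and $Y$ be projective K3 surfaces.
\begin{itemize}
\item[(i)] If there is a Hodge isometry $H^2(X,\Z)\to H^2(Y,\Z)$, then $X\simeq Y$. If it sends an ample class to an ample class, then it is induced by a unique isomorphism.
\item[(ii)] A class of $\Pic(X)$ in the positive cone is ample if it has positive degree on every smooth rational curve.
\item[(iii)] If $r\in\Pic(X)$ has square $-2$, then $r$ or $-r$ is effective. Up to sign, every class of positive square in $\Pic(X)$ can be made nef by reflections in such classes $r$.
\item[(iv)] For $12\le\rho\le20$, a lattice of signature $(2,20-\rho)$ has a primitive embedding in the K3 lattice, unique up to isometry. It is the transcendental lattice of the very general member of a family of dimension $20-\rho$.
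\end{itemize}
\end{proposition}

\subsection{Rational maps}
The pull-back by a rational map is defined by pulling back to a resolution of its indeterminacy and then pushing forward.

\begin{lemma}[Pull-backs]\label{LemmaMaps}
Let $f:X\dashrightarrow Y$ and $g:Y\dashrightarrow Z$ be dominant rational maps between projective K3 or abelian surfaces. Then $(g\circ f)^*=f^*g^*$ on Picard groups, and $X$ is isogenous to $Y$.
\end{lemma}
\begin{proof}
The pull-back of a non-zero holomorphic $2$-form on $Y$ is a non-zero holomorphic $2$-form on $X$, so it vanishes nowhere. Hence $f$ is \'etale on its domain of definition. Outside a finite subset of $X$, the map $f$ is therefore a morphism into the domain of definition of $g$. This gives the first assertion.

The space $T(X)_\Q$ is the smallest rational Hodge substructure of $H^2(X,\Q)$ whose complexification contains $H^{2,0}(X)$, and it is unchanged by blowing up. Pull-back to a resolution of $f$ is an injective morphism of Hodge structures that is bijective on $H^{2,0}$. Thus it maps $T(Y)_\Q$ isomorphically onto $T(X)_\Q$.
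\end{proof}

\section{Preliminary results}

From now on, $V=\F_2^4$ and $\Omega=V-\{0\}$.

\subsection{Symplectic quotients}\label{SecQuotient}
Let $G\simeq(\Z/2\Z)^4$ act faithfully on a K3 surface $X$, fixing the holomorphic $2$-form. Each involution has eight fixed points \cite{NikAut}. The stabilizer of a point is a finite abelian subgroup of $\mathrm{SL}_2(\C)$, so it is cyclic and has order at most $2$. Thus $120$ points have non-trivial stabilizer, and $X/G$ has $15$ nodes.

Let $\beta:\widetilde X\to X$ be the blow-up of these $120$ points. Then $X'=\widetilde X/G$ is the minimal resolution of $X/G$, and it is a K3 surface. Let $\widetilde\pi:\widetilde X\to X'$ and $\pi:X\dashrightarrow X'$ be the quotient maps.

Put $\Lambda=H^2(X,\Z)^G$, and let $\Lambda'\subseteq H^2(X',\Z)$ be the orthogonal complement of the $15$ exceptional curves. The map $\pi^*$ kills the classes of these curves. For $y\in\Lambda'$ we have $\widetilde\pi^*y=\beta^*\pi^*y$, and so $(\pi^*y)^2=16y^2$. It follows that
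$$
j=\tfrac14\pi^*:\Lambda'_\Q\to\Lambda_\Q
$$
is a Hodge isometry. We need to know what it does to integral classes.

\begin{lemma}[Cohomology of the quotient]\label{LemmaQuotient}
One can label the exceptional curves of $X'$ as $E_a$ for $a\in\Omega$, and find a sublattice $\Pi\simeq U(2)^3$ and a class $E_0$ of square $-2$ in $H^2(X',\Z)$, such that:
\begin{itemize}
\item[(i)] $\Lambda'$ is the orthogonal sum $\Pi\oplus\Z E_0$;
\item[(ii)] $\frac12\sum_{a\in B}E_a\in H^2(X',\Z)$ for every affine hyperplane $B\subseteq V$;
\item[(iii)] $j$ maps $\Pi\oplus2\Z E_0$ onto $\Lambda$.
\end{itemize}
\end{lemma}

The class $E_0$ need not be algebraic.

\begin{proof}
Suppose first that $X$ is the Kummer surface of an abelian surface $A$, and that $G=A[2]\simeq V$ acts by translations. Let $E_a$, for $a\in V$, be the sixteen curves over the $2$-torsion points, and let $\Pi$ be their orthogonal complement. It is classical that $\Pi\simeq U(2)^3$, that $\Pi_\Q$ is naturally identified with $H^2(A,\Q)$, and that (ii) holds; see \cite[VIII.5]{BHPV}. In particular, $\Delta=\frac12\sum_{a\in V}E_a$ is integral.

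Multiplication by $2$ induces a $G$-invariant rational self-map of $X$ of degree $16$. It identifies $X'$ with $X$, and the exceptional curves with the $E_a$ for $a\ne0$. We have $\pi^*=4$ on $\Pi$ and $\pi^*E_0=2\Delta$. Hence $j$ is the identity on $\Pi$, and $j(2E_0)=\Delta$.

An element of $\Lambda'$ has the form $w+cE_0$ with $w\in\Pi_\Q$ and $c\in\Q$. Its product with $\Delta$ is $-c$, so $c\in\Z$, and then $w\in\Pi$. This proves (i). Similarly, an element of $\Lambda$ has the form $w+c\Delta$, and its product with $E_0$ is $-c$. Hence $\Lambda=\Pi\oplus\Z\Delta$, which proves (iii).

In a family of K3 surfaces with a fibrewise symplectic action of $G$, the surfaces $\widetilde X$ and $X'$ form smooth families, and $\pi^*$ is locally constant. So it remains to recall why every pair $(X,G)$ deforms to a Kummer pair.

By \cite[Theorem 4.7]{NikAut}, the image of a finite abelian symplectic group in the isometry group of the K3 lattice $\Gamma$ depends, up to conjugacy, only on the abstract group. Fix this subgroup $G\subseteq O(\Gamma)$. Let $\mathcal P$ be the space of pairs $([\omega],\kappa)\in\Pro(\Gamma^G_\C)\times\Gamma^G_\R$ such that
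$$
\omega^2=0,\qquad\omega\cdot\overline\omega>0,\qquad\kappa\cdot\omega=0,\qquad\kappa^2>0,
$$
and such that no vector of square $-2$ in $\Gamma$ is orthogonal to both $\omega$ and $\kappa$. By the Torelli theorem and the surjectivity of the refined period map \cite[VIII.11--14]{BHPV}, this space parametrizes marked K3 surfaces with the given action of $G$ and an invariant K\"ahler class. Locally on $\mathcal P$, these surfaces are fibres of the Kuranishi family over its $G$-fixed locus, and $G$ acts fibrewise on that family.

Since $\mathcal P$ is non-empty, no vector of square $-2$ is orthogonal to $\Gamma^G$. The last condition in the definition of $\mathcal P$ therefore removes a locally finite union of submanifolds of real codimension $3$. Thus $\mathcal P$ has two components, distinguished by the orientation of the positive $3$-space spanned by $\operatorname{Re}\omega$, $\operatorname{Im}\omega$ and $\kappa$. Changing the sign of the marking exchanges them. Hence any two pairs $(X,G)$ are deformation equivalent.
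\end{proof}

\subsection{A lattice of rank sixteen}
Consider the rational quadratic space with orthogonal basis consisting of $h$ and $e_a$ for $a\in\Omega$, where
$$
h^2=14,\qquad e_a^2=-2.
$$
Let $S$ be the group of vectors
\begin{equation}\label{EqCoordinates}
\frac12\Big(xh-\sum_{a\in\Omega}z_ae_a\Big),\qquad x,z_a\in\Z,
\end{equation}
for which the function $V\to\F_2$ given by $0\mapsto x$ and $a\mapsto z_a$ modulo $2$ is affine. In particular, the number of odd integers among $x$ and the $z_a$ is $0$, $8$ or $16$.

For a non-zero linear form $p$ on $V$, put
$$
F_p=\frac12\Big(h-\sum_{a\in\Omega,\ p(a)=0}e_a\Big).
$$
The vectors $h$, $e_a$ and $F_p$ generate $S$. For $p\ne q$ they satisfy
$$
F_p^2=0,\qquad F_p\cdot F_q=2,\qquad F_p\cdot h=7,\qquad
F_p\cdot e_a=\begin{cases}1&\mbox{if }p(a)=0,\\0&\mbox{if }p(a)=1.\end{cases}
$$
So $S$ is an even lattice of signature $(1,15)$. There are $32$ affine functions on $V$, and therefore
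$$
\disc S=\frac{14\cdot2^{15}}{32^2}=448.
$$
The polarization that we will use is
$$
L=\frac12\Big(11h-7\sum_{a\in\Omega}e_a\Big)\in S.
$$
It satisfies
$$
L^2=56,\qquad L\cdot h=77,\qquad L\cdot e_a=7,\qquad L\cdot F_p=14,\qquad L/2\notin S.
$$

\begin{lemma}[Embedding $S$]\label{LemmaEmbedding}
In the notation of Lemma \ref{LemmaQuotient}, let $h'=2u+cE_0$ with $u\in\Pi$ and $c$ odd, and suppose that $h'^2=14$. Then $h\mapsto h'$, $e_a\mapsto E_a$ defines a primitive embedding of $S$ in $H^2(X',\Z)$. Its orthogonal complement is contained in $\Pi\oplus2\Z E_0$.
\end{lemma}
\begin{proof}
The map preserves products, and it sends $F_p$ to
$$
u+\frac{c+1}{2}E_0-\frac12\sum_{a\in V,\ p(a)=0}E_a,
$$
which is integral. So it embeds $S$ in $H^2(X',\Z)$. The orthogonal complement of the image is $h'^\perp\cap\Lambda'$. If $w+kE_0$ belongs to it, with $w\in\Pi$, then $ck=u\cdot w$ is even, and so $k$ is even.

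Write $h'\cdot\Lambda'=d\Z$ with $d>0$. Then $d$ is even and divides $14$. If $d=14$, then $h'/7\in\Lambda'^*$. As $\disc\Lambda'=2^7$, this would give $h'/7\in\Lambda'$, which is impossible because $h'^2=14$. Hence $d=2$. By \eqref{EqDisc}, the orthogonal complement has discriminant $14\cdot2^7/4=448$. The saturation of the image of $S$ therefore has discriminant $448=\disc S$, so the embedding is primitive.
\end{proof}

\begin{lemma}[The Picard lattice]\label{LemmaPicard}
If $X$ is a projective K3 surface with $T(X)\simeq T$, then $\Pic(X)\simeq S$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{LemmaEmbedding} to a Kummer surface as follows. Let $u_1,u_2$ be a basis of one summand $U(2)$ of $\Pi$, with $u_i^2=0$ and $u_1\cdot u_2=2$, and take $h'=2(u_1+u_2)+E_0$. The orthogonal complement of $S$ contains the other two summands $U(2)$ and the vectors $u_2-u_1$ and $u_1+2E_0$. Together these span a copy of $T$. Since $\disc T=16\cdot28=448$, this copy is the whole complement. We conclude by the uniqueness in Proposition \ref{PropK3}(iv).
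\end{proof}

The group $\GL(V)$ acts on $S$ by permuting the $e_a$ and fixing $h$. It also fixes $L$.

\begin{lemma}[Symmetries of the discriminant]\label{LemmaIndex}
The image of $\GL(V)\times\{\pm1\}$ in $O(A_S)$ has index $2$.
\end{lemma}
\begin{proof}
The preceding proof and Section \ref{SecLattices} give $O(A_S)\simeq O(A_T)$. We have $T=T_0(2)$, where $T_0$ is even of rank $6$ and discriminant $7$. Thus $A_T$ is the orthogonal sum of a cyclic group of order $7$ and the group $\frac12T/T\simeq T_0/2T_0$. On the latter, the discriminant form is the non-degenerate $\F_2$-valued quadratic form $t\mapsto t^2/2$, with the square taken in $T_0$. Consequently
$$
O(A_S)\simeq O_6^\epsilon(\F_2)\times\{\pm1\}
$$
for some sign $\epsilon$. The groups $O_6^+(\F_2)$ and $O_6^-(\F_2)$ have orders $40320$ and $51840$.

For linearly independent $a,b\in V$, the vector $y_{a,b}=\frac12(h+e_a+e_b+e_{a+b})$ lies in $S^*$. Indeed, a linear form $p$ vanishes on one or three of $a,b,a+b$, so $y_{a,b}\cdot F_p$ is $4$ or $5$. If $a,b,c$ are linearly independent, then $y_{a,b}-y_{a,c}$ has exactly four odd coordinates when written in the form \eqref{EqCoordinates}, so it is not in $S$. Hence $\GL(V)$ acts non-trivially on $A_S$.

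The group $\GL(V)$ is simple of order $20160$. It therefore acts trivially on the part of order $7$ and embeds in $O_6^\epsilon(\F_2)$. Since $7\nmid51840$, we get $\epsilon=+$. Finally, $-1$ acts non-trivially on the part of order $7$. So the image has order $40320$ in a group of order $80640$.
\end{proof}

\subsection{Fifteen involutions}
The following isometries are modelled on translation by a $2$-torsion section of an elliptic fibration with eight fibres of type $I_2$, as in van Geemen and Sarti \cite{vGS}.

\begin{lemma}[The group]\label{LemmaGroup}
There is a subgroup $G\subseteq O(S)$, isomorphic to $(\Z/2\Z)^4$, that acts trivially on $A_S$ and satisfies $S_\Q^G=\Q L$.
\end{lemma}
\begin{proof}
Fix a non-zero linear form $p$. For the eight elements $a$ with $p(a)=1$, put $\varepsilon_a=\frac12F_p-e_a$. These vectors are pairwise orthogonal, have square $-2$, and are orthogonal to $L$. The vectors $\varepsilon_a\pm\varepsilon_b$ belong to $S$, and so does
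$$
m_p=\frac12\sum_{p(a)=1}\varepsilon_a=h-\sum_{a\in\Omega,\ p(a)=0}e_a-\frac12\sum_{p(a)=1}e_a.
$$
They generate a lattice $W\subseteq S$ which is the $E_8$ lattice with its form multiplied by $-2$. In particular, $W^*=\frac12W$.

Let $\tau_p$ be the isometry of $S_\Q$ that is $-1$ on $W_\Q$ and $1$ on its orthogonal complement:
$$
\tau_p(y)=y+\sum_{p(a)=1}(y\cdot\varepsilon_a)\varepsilon_a.
$$
For $y\in S^*$, the orthogonal projection of $y$ to $W_\Q$ lies in $W^*$, so $\tau_p(y)-y\in W\subseteq S$. Thus $\tau_p$ preserves $S$ and acts trivially on $A_S$. It fixes $L$, and
\begin{equation}\label{EqTau}
\tau_p(e_b)=\begin{cases}e_b+m_p&\mbox{if }p(b)=0,\\F_p-e_b&\mbox{if }p(b)=1.\end{cases}
\end{equation}

Let $q\ne p$ be another non-zero linear form, and put $s=p+q$. We claim that $\tau_p\tau_q=\tau_s$. Let $\sigma_{ik}$ be the sum of the $e_a$ with $a\in\Omega$, $p(a)=i$ and $q(a)=k$. For $p(a)=1$, the pair $(F_q\cdot\varepsilon_a,\ m_q\cdot\varepsilon_a)$ is $(0,-1)$ if $q(a)=0$ and $(1,0)$ if $q(a)=1$. Therefore
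$$
\begin{aligned}
\tau_p(F_q)&=F_q+2F_p-\sigma_{11}=F_s+m_p=F_p+m_s,\\
\tau_p(m_q)&=m_q-2F_p+\sigma_{10}=\tfrac12(\sigma_{01}-\sigma_{11})=F_s-F_p=m_s-m_p.
\end{aligned}
$$
Together with \eqref{EqTau}, this gives
$$
\tau_p\tau_q(e_b)=\begin{cases}
(e_b+m_p)+(m_s-m_p)&\mbox{if }(p(b),q(b))=(0,0),\\
(F_p-e_b)+(F_s-F_p)&\mbox{if }(p(b),q(b))=(1,0),\\
(F_s+m_p)-(e_b+m_p)&\mbox{if }(p(b),q(b))=(0,1),\\
(F_p+m_s)-(F_p-e_b)&\mbox{if }(p(b),q(b))=(1,1).
\end{cases}
$$
In each case the result is $\tau_s(e_b)$. Since $L$ and the $e_b$ span $S_\Q$, the claim follows.

Hence the identity and the fifteen involutions $\tau_p$ form a group $G\simeq(\Z/2\Z)^4$. Each $\tau_p$ has trace $0$ on $S_\Q$, so the space of invariants has dimension $16/16=1$. It contains $L$.
\end{proof}

\section{Construction of the maps}

\subsection{Markings}
An \emph{$S$-marking} of a projective K3 surface $X$ is an isometry $\mu$ from $S$ onto $\Pic(X)$ such that $\mu(h)$ is nef and each $\mu(e_a)$ is effective.

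Every $X$ with $\Pic(X)\simeq S$ has an $S$-marking, by Proposition \ref{PropK3}(iii). Indeed, we first make $\mu(h)$ nef. We then reflect in those $\mu(e_a)$ that are not effective, which does not change $\mu(h)$ or the other $\mu(e_b)$.

\begin{lemma}[Ampleness]\label{LemmaAmple}
If $\mu$ is an $S$-marking of $X$, then $\mu(L)$ is ample.
\end{lemma}
\begin{proof}
Identify $S$ with $\Pic(X)$. Since $L^2>0$ and $L\cdot h>0$, the class $L$ lies in the positive cone. Let $C$ be a smooth rational curve, and write its class in the form \eqref{EqCoordinates}. From $C\cdot h\ge0$ and $C^2=-2$ we get
$$
x\ge0,\qquad\sum_az_a^2=7x^2+4.
$$
We have to show that
$$
L\cdot C=\frac72\Big(11x-\sum_az_a\Big)
$$
is positive.

If $x=0$, then at most four of the $z_a$ are odd, so none is. Hence $C=\pm e_a$ for some $a$. As $e_a$ is effective, $C=e_a$ and $L\cdot C=7$.

If $x=1$, then $\sum z_a\le\sum z_a^2=11$. Equality would force eleven of the $z_a$ to be $1$ and the others to be $0$. There would then be exactly twelve odd coordinates, which is impossible.

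If $x\ge2$, then the Cauchy--Schwarz inequality gives
$$
\Big(\sum_az_a\Big)^2\le15(7x^2+4)=105x^2+60<121x^2.
$$
Thus $L\cdot C>0$ in all cases, and Proposition \ref{PropK3}(ii) applies.
\end{proof}

\subsection{The quotient step}

\begin{proposition}[A quotient of the same kind]\label{PropStep}
Let $(X,\mu)$ be an $S$-marked K3 surface. There are an $S$-marked K3 surface $(X',\mu')$ and a rational map $\pi:X\dashrightarrow X'$ of degree $16$ such that
$$
\pi^*\mu'(L)=11\mu(L).
$$
Moreover, the lattices $T(X)$ and $T(X')$ are Hodge isometric.
\end{proposition}
\begin{proof}
Identify $S$ with $\Pic(X)$. The group $G$ of Lemma \ref{LemmaGroup} acts trivially on $A_S$. By \eqref{EqGlue}, its action extends to $H^2(X,\Z)$ by the identity on $T(X)$. These are Hodge isometries fixing the ample class $L$, so they come from a faithful symplectic action of $G$ on $X$. We use the notation of Section \ref{SecQuotient} for this action.

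Since $\Lambda_\Q=\Q L\oplus T(X)_\Q$, we have $T(X)=L^\perp\cap\Lambda$. This lattice has discriminant $\disc S=448$, while $\disc\Lambda=2^6\cdot8=512$ by Lemma \ref{LemmaQuotient}(iii). Writing $L\cdot\Lambda=d\Z$ with $d>0$, formula \eqref{EqDisc} gives
$$
d^2=\frac{56\cdot512}{448}=64.
$$
So $L\cdot\Lambda=8\Z$.

Write $j^{-1}(L)=w+2cE_0$ with $w\in\Pi$ and $c\in\Z$. Then $w\in8\Pi^*=4\Pi$, say $w=4u$. The integer $c$ is odd, since otherwise $L/2$ would lie in $\Lambda$ and hence in $\Pic(X)$. Put
$$
h'=\tfrac12j^{-1}(L)=2u+cE_0.
$$
This is an integral class of type $(1,1)$ and of square $14$, and $\pi^*h'=2L$. It is nef, because $\widetilde\pi^*h'=2\beta^*L$ is nef and $\widetilde\pi$ is finite and surjective.

Lemma \ref{LemmaEmbedding} gives a primitive embedding $\mu':S\to\Pic(X')$ with $\mu'(h)=h'$ and $\mu'(e_a)=E_a$. By Lemma \ref{LemmaMaps}, the surface $X'$ has Picard number $16$. Hence $\mu'$ is onto, and it is an $S$-marking. As $\pi^*E_a=0$ for $a\in\Omega$, we obtain
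$$
\pi^*\mu'(L)=\frac12\Big(11\pi^*h'-7\sum_{a\in\Omega}\pi^*E_a\Big)=11L.
$$

Finally, Lemma \ref{LemmaEmbedding} shows that $T(X')$ is the orthogonal complement of $h'$ in $\Pi\oplus2\Z E_0$. By Lemma \ref{LemmaQuotient}(iii), the Hodge isometry $j$ maps it onto $L^\perp\cap\Lambda=T(X)$.
\end{proof}

As a numerical check, $\widetilde\pi^*\mu'(L)$ is $11\beta^*L$ minus $7$ times each of the $120$ exceptional curves, and its square is $11^2\cdot56-120\cdot7^2=16\cdot56$, as it should be.

\subsection{Closing the chain}

\begin{lemma}[At most two polarized surfaces]\label{LemmaLoop}
Let $(X_i,\mu_i)$, for $i=0,1,2$, be $S$-marked K3 surfaces with Hodge isometric transcendental lattices. Then the three surfaces are isomorphic. Furthermore, for some $i<k$ there is an isomorphism $\psi:X_k\to X_i$ with $\psi^*\mu_i(L)=\mu_k(L)$.
\end{lemma}
\begin{proof}
Choose Hodge isometries $t_i:T(X_0)\to T(X_i)$. By Proposition \ref{PropK3}(iv), each $t_i$ extends to an isometry of the full cohomology lattices. This extension is a Hodge isometry, so $X_i\simeq X_0$.

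Through $\mu_i$ and $t_i$, the gluing map of $H^2(X_i,\Z)$ becomes a map $\gamma_i:A_S\to A_{T(X_0)}$. Consider the three elements $\gamma_0^{-1}\gamma_i$ of $O(A_S)$. By Lemma \ref{LemmaIndex}, two of them lie in the same coset of the image of $\GL(V)\times\{\pm1\}$. So there are $i<k$, an element $g\in\GL(V)$ and a sign $\epsilon$ with
$$
\gamma_k\circ g=\epsilon\gamma_i.
$$
By \eqref{EqGlue}, the isometry
$$
(\mu_kg\mu_i^{-1})\oplus(\epsilon t_kt_i^{-1}):\Pic(X_i)\oplus T(X_i)\to\Pic(X_k)\oplus T(X_k)
$$
extends to a Hodge isometry $H^2(X_i,\Z)\to H^2(X_k,\Z)$. Since $g$ fixes $L$, it sends $\mu_i(L)$ to $\mu_k(L)$. These classes are ample by Lemma \ref{LemmaAmple}, so Proposition \ref{PropK3}(i) gives $\psi$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
By Lemma \ref{LemmaPicard}, the surface $X_0=X$ has an $S$-marking $\mu_0$. Two applications of Proposition \ref{PropStep} give maps of degree $16$
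$$
X_0\dashrightarrow X_1\dashrightarrow X_2
$$
between $S$-marked surfaces $(X_i,\mu_i)$ with Hodge isometric transcendental lattices. Take $i<k$ and $\psi$ as in Lemma \ref{LemmaLoop}, and put $r=k-i\in\{1,2\}$. The composition of $X_i\dashrightarrow X_k$ with $\psi$ is a self-map $f_0$ of $X_i$ of degree $16^r$. By Lemma \ref{LemmaMaps}, it satisfies $f_0^*\mu_i(L)=11^r\mu_i(L)$.

Let $f=f_0$ if $r=2$, and $f=f_0\circ f_0$ if $r=1$. Then $\lambda_2(f)=256$. By Lemma \ref{LemmaMaps} again,
$$
(f^n)^*\mu_i(L)\cdot\mu_i(L)=56\cdot121^n\quad\mbox{for all }n\ge1.
$$
Since $\mu_i(L)$ is ample, $\lambda_1(f)=121$. As $X_i\simeq X$, we may regard $f$ as a self-map of $X$.

Finally, the transcendental lattice of an abelian surface, or of its Kummer surface, has rank at most $5$, whereas $T$ has rank $6$. So $X$ is isogenous to neither.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMeasure}]
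We use the following theorem of Guedj \cite{Guedj}; see also \cite{DNT}. If a dominant rational self-map $f$ of a smooth projective surface has $\lambda_2>\lambda_1$, then for every smooth probability measure $\nu$ the measures $\lambda_2^{-n}(f^n)^*\nu$ converge to a measure $\nu_f$ independent of $\nu$. This is the unique measure of maximal entropy of $f$. It is mixing, and its Lyapunov exponents are at least $\frac12\log(\lambda_2/\lambda_1)$.

In our case $f^*\omega$ is a constant multiple of $\omega$, so $f^*\vol_X$ is a constant multiple of $\vol_X$. Comparing total masses gives $f^*\vol_X=256\vol_X$. Hence $\nu_f=\vol_X$, and the lower bound for the exponents is $\frac12\log(256/121)=\log(16/11)$. The last assertion follows from Theorem \ref{ThmMain} and Lemma \ref{LemmaMaps}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmLog}]
We show that $\varphi=(\varphi_1,\varphi_2)$ is the quotient by the involution $(x,y)\mapsto(x^{-1},y^{-1})$. In the coordinates $a=(1-x)/(1+x)$ and $b=(1-y)/(1+y)$, this involution is $(a,b)\mapsto(-a,-b)$. Its field of invariants is generated by $u=a^2$ and $s=b/a$. A substitution gives
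$$
\varphi_1=\frac{1-b^2}{1-a^2}=\frac{1-s^2u}{1-u},\qquad
\varphi_2=\frac{a+b}{a-b}=\frac{1+s}{1-s}.
$$
Hence $\C(\varphi_1,\varphi_2)=\C(u,s)$, and $\varphi$ has degree $2$. Since $du\wedge ds=2\,da\wedge db$, we get
$$
\varphi^*\eta=\frac{(1-s^2)\,du}{(1-u)(1-s^2u)}\wedge\frac{2\,ds}{1-s^2}
=\frac{4\,da\wedge db}{(1-a^2)(1-b^2)}=\frac{dx}{x}\wedge\frac{dy}{y}.
$$
\end{proof}

\end{document}
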